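\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ee}{{\mathrm e}}
\newcommand{\mm}{{\mathbf m}}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\begin{document}

\title[Pisot substitutions along the primes]{A prime number theorem for Pisot substitutions, and Cobham's theorem on the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a prime number theorem for primitive substitutions whose iterates have lengths given by a Pisot recurrence, and for any finite number of them at once.

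Let $\alpha_1,\dots,\alpha_r$ be pairwise multiplicatively independent Pisot numbers and let $x^{(i)}$ be generated by such a substitution with dominating eigenvalue $\alpha_i$.
Then $(x^{(1)}_p,\dots,x^{(r)}_p)$ has a limit distribution when $p$ runs over the primes, the same as along the integers coprime to some fixed integer.
It follows that two of these sequences can agree at almost all primes only if they are periodic on the primes, and that Gelfond's problem on the digit sums of primes has the expected answer in any number of independent bases.
\end{abstract}

\maketitle

\section{Introduction}

How much do the digits of an integer in one numeration system know about its digits in another one, or about its prime factors?
The first question was answered for finite automata by A.~Cobham \cite{Cob69}.
Since automatic sequences are the codings of fixed points of constant length substitutions \cite{Cob72}, it makes sense for all substitutions, and F.~Durand settled it in that generality.

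\medskip

{\bf Cobham's theorem for substitutions.} \cite{Dur11}
{\it If $\alpha$ and $\beta$ are multiplicatively independent Perron numbers, a sequence that is both $\alpha$-substitutive and $\beta$-substitutive is ultimately periodic.}

\medskip

The second question was raised by A.~O.~Gelfond \cite{Gel68}, who asked for the distribution of the sum of digits of primes in residue classes.
C.~Mauduit and J.~Rivat solved this problem in \cite{MR10} and treated the Rudin--Shapiro sequence in \cite{MR15}.
C.~M\"ullner \cite{Mul17} then proved a prime number theorem for primitive automatic sequences (see \cite{ADM22} for the non-primitive ones).

Much less is known outside a single integer base.
M.~Drmota, C.~M\"ullner and L.~Spiegelhofer \cite{DMS25} obtained a prime number theorem, and much finer results, for the sum of digits in the Fibonacci numeration system.
The last digits of primes in Pisot numeration systems are studied in \cite{CV26}.
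M.~Drmota, C.~Mauduit and J.~Rivat \cite{DMR20} combined the two questions, for strongly multiplicative digital functions in two coprime bases.

In this paper we answer both questions together for the following class.

\begin{defi}
\label{defi:pisot}
Let $\alpha$ be a Pisot number (integers $\geq 2$ are allowed).
A sequence is {\em Pisot $\alpha$-substitutive} if it is the image by a coding of a fixed point $\sigma^\omega(a)$ of a primitive substitution $\sigma$ such that, for every letter $b$, there is $\ell_b>0$ with
$$
\lim_{k\to\infty}\left(|\sigma^k(b)|-\ell_b\alpha^k\right)=0 .
$$
\end{defi}

The condition holds for primitive substitutions of constant length, and for those whose characteristic polynomial is the minimal polynomial of a Pisot number.
It only concerns lengths.
So it also holds for every primitive substitution that projects letter-to-letter onto one of these, whatever its other eigenvalues.
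This is how automata reading Fibonacci or Tribonacci expansions arise.
For instance, $(0,j)\mapsto(0,j)(1,j+1)$, $(1,j)\mapsto(0,j)$, with $j\in\ZZ/m\ZZ$, generates the Fibonacci sum of digits modulo $m$.

We write $\ee(t)=\exp(2\pi i t)$. The letter $p$ under a sum runs over the primes, and $\pi(X)$ is the number of primes up to $X$.

\begin{theo}
\label{theo:main}
Let $r\geq 1$, let $\alpha_1,\dots,\alpha_r$ be pairwise multiplicatively independent Pisot numbers, and let $x^{(i)}\in A_i^\NN$ be Pisot $\alpha_i$-substitutive.
There is an integer $Q\geq 1$ with the following property.
For all maps $f_i:A_i\to\mathbb C$, the sequence $f(n)=\prod_i f_i(x^{(i)}_n)$ satisfies
$$
\lim_{X\to\infty}\frac{1}{\pi(X)}\sum_{p\leq X}f(p)
=\lim_{X\to\infty}\frac{\sum_{n\leq X,\ (n,Q)=1}f(n)}{\#\{n\leq X \mid (n,Q)=1\}},
$$
and both limits exist.
They are zero if, for some $i$, the sequence $f_i(x^{(i)}_n)\ee(n\theta)$ has mean zero for every real $\theta$.
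\end{theo}

To our knowledge this is new already for $r=1$ when $\alpha_1$ is irrational, and for $r\geq 2$ when all the $\alpha_i$ are integers, apart from the cases quoted above and those that reduce to Vinogradov's equidistribution theorem.
Here are three consequences.
The first one says that, within this class, Cobham's theorem only needs the values at the primes.
For agreement on a set of integers of density one, in integer bases, see \cite{BK20}.

\begin{coro}
\label{coro:cobham}
Let $\alpha$ and $\beta$ be multiplicatively independent Pisot numbers, let $x$ be Pisot $\alpha$-substitutive and let $y$ be Pisot $\beta$-substitutive.
If $x_p=y_p$ for a set of primes of relative density one, then there is a periodic sequence $z$ such that $x_p=y_p=z_p$ for all but finitely many primes $p$.
\end{coro}

\begin{coro}
\label{coro:dichotomy}
In a Pisot $\alpha$-substitutive sequence, each letter occurs either at finitely many primes or at a set of primes of positive relative density.
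\end{coro}

\begin{coro}
\label{coro:gelfond}
Let $q_1,\dots,q_r\geq 2$ be pairwise multiplicatively independent integers, let $s_{q_i}$ be the sum of digits in base $q_i$, and let $m_i\geq 1$ be coprime to $q_i-1$.
Then $(s_{q_i}(p)\bmod m_i)_{1\leq i\leq r}$ is equidistributed in $\prod_i\ZZ/m_i\ZZ$.
\end{coro}

Let us describe the proof and its debts.
We view a sequence as a self-similar tiling of the line.
A theorem of M.~Barge and J.~Kellendonk \cite{BK13} and the structure theory of B.~Host and B.~Kra \cite{HK05} split it into an almost periodic part and a part with small Gowers norms.
For automatic sequences such a splitting is due to J.~Byszewski, J.~Konieczny and C.~M\"ullner \cite{BKM23}, and our recursion for Gowers norms is modelled on \cite{Kon19}.
We then cut the expansion of a number into boundedly many blocks of digits, and remove all blocks but one by the Cauchy--Schwarz inequality.
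This idea comes from Spiegelhofer's work on the Thue--Morse sequence \cite{Spi20}, and is also used in \cite{DMS25}.
Here we keep a block in the middle of the expansion, and we choose the shifts with a quantitative Kronecker theorem.
One estimate then covers both kinds of sums in Vaughan's identity, for any number of numeration systems.
Multiplicative independence is used once, in a height computation.

The condition on lengths is essential to our method, since it makes each block a function of a few linear phases.
We obtain nothing for substitutions that fail it, in particular when the dominating eigenvalue is not a Pisot number.

\section{Substitutions, tilings and Gowers norms}

We keep the terminology of \cite{Dur11} for words and substitutions.
We write $\|t\|$ for the distance from $t$ to $\ZZ$, and take the maximum over the coordinates when $t$ is a vector.
Powers of a Pisot number are Pisot numbers and generate the same field, so we may always replace a substitution by one of its powers.
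We recall that a linear recurrent sequence tending to $0$ does so exponentially fast.

\subsection{Self-similar tilings}

Let $\alpha$ be a Pisot number of degree $d$.
Let $\sigma$ be a substitution, not necessarily primitive, whose letters have lengths $\ell_a\in\QQ(\alpha)$, $\ell_a>0$.
We extend $\ell$ additively to words and suppose that $\ell(\sigma(a))=\alpha\ell_a$.
The {\em tile} $(a,v)$ is the interval $[v,v+\ell_a)$ with label $a$.
The {\em inflation} $\Phi$ replaces it by the tiles of $\sigma(a)$, laid side by side from $\alpha v$.
The image of a tile by $\Phi^k$ is a {\em supertile of order $k$}.
An {\em $\alpha$-tiling} is a tiling of $\RR$ that is fixed by $\Phi$ and in which all labels occur.

For $v\in\QQ(\alpha)$, let $v^*\in\RR^{d-1}$ be the vector of the other conjugates of $v$, and let $|v^*|$ be their largest modulus.
If $d=1$ we put $|v^*|=0$.
For an integer $q\geq 1$, the map $v\mapsto(v,v^*)$ identifies $\Gamma=q^{-1}\ZZ[\alpha]$ with a lattice of $\RR^d$.

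\begin{lemma}
\label{lemma:vertices}
For an $\alpha$-tiling $T$ there are $\Gamma$ as above and $C_0\geq 1$ such that all vertices $v$ of $T$ belong to $\Gamma$ and satisfy $|v^*|\leq C_0$.
The common refinement $T\vee T'$ of two $\alpha$-tilings is an $\alpha$-tiling.
\end{lemma}

\begin{proof}
The left endpoint $v$ of a tile is $\alpha v'+w$, where $v'$ is the left endpoint of its parent tile and $w$ belongs to a finite subset of $\QQ(\alpha)$.
The tile containing $0$ is its own parent, so its endpoints are in $\QQ(\alpha)$.
Hence all vertices lie in some $\Gamma$.
The successive parents of any tile end up touching $0$, and multiplication by $\alpha$ contracts $v^*$. So $v^*$ is bounded.

Label the intersection of $(a,v)\in T$ and $(a',v')\in T'$ by $(a,a',v'-v)$.
The number $v'-v$ lies in a bounded part of a lattice, so there are finitely many labels.
The label determines the length and the way the inflated intersection is subdivided.
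\end{proof}

A {\em step function} is a family $F=(F_a)$ of real right-continuous functions $F_a$ on $[0,\ell_a)$, each with finitely many steps.
We extend $F_a$ by $0$.
For a tiling $T$ we put $F^T(x)=F_a(x-v)$ when $x$ lies in the tile $(a,v)$ of $T$, and we call $F^T$ a step function of $T$.
For $k\geq 0$ and $0\leq t<\ell_a$, let $F_{a,k}(t)$ be the value of $F$ at the point $\alpha^kt$ of the supertile $\Phi^k(a,0)$.
If $T$ is an $\alpha$-tiling, then
\begin{equation}
\label{eq:selfsim}
F^T(\alpha^kx)=F_{a,k}(x-v)\quad\hbox{for $x$ in the tile $(a,v)$ of $T$.}
\end{equation}

When $\sigma$ is primitive, $\Omega$ denotes its tiling space: the set of tilings whose finite patches all occur in supertiles.
The flow $U\mapsto U-x$ acts on $\Omega$, and we also view $F$ as the function $U\mapsto F^U(0)$ on $\Omega$.

\subsection{From sequences to tilings}

\begin{lemma}
\label{lemma:sampling}
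Let $x\in A^\NN$ be Pisot $\alpha$-substitutive w.r.t. $\sigma$.
After replacing $\sigma$ and $\alpha$ by a power, there is an $\alpha$-tiling $T\in\Omega$ such that, for every $f:A\to\RR$, some step function $F$ satisfies
$$
F^T(n+u)=f(x_n)\qquad\hbox{for all } n\in\NN \hbox{ and } u\in[1/4,3/4].
$$
\end{lemma}

\begin{proof}
Let $x=\phi(z)$ with $z=\sigma^\omega(a)$.
We have $\ell(\sigma(b))=\alpha\ell_b$, so $\alpha$ is the dominating eigenvalue of $\sigma$.
It is simple, so its spectral projector has entries in $\QQ(\alpha)$, and $\ell_b\in\QQ(\alpha)$.
The error in Definition \ref{defi:pisot} is linear recurrent, hence $O(\rho^k)$ with $\rho<1$.
Any prefix $w$ of $z$ can be written $\sigma^j(w_j)\cdots\sigma(w_1)w_0$ with words $w_i$ of bounded length.
Therefore we can fix $k$ such that
$$
\left||\sigma^k(w)|-\alpha^k\ell(w)\right|<1/4\quad\hbox{for all prefixes $w$ of $z$.}
$$
Give the letter $b$ the length $\alpha^k\ell_b$ and tile $[0,\infty)$ according to $z$.
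The map sending $b$ to the last letter of $\sigma(b)$ preserves the set of letters $b$ such that $ba$ occurs in $z$, so it has a periodic point there.
Thus the tiling extends to some $T\in\Omega$ fixed by a power of $\Phi$.

Suppose that in $z=\sigma^k(z)$ the position $n$ is the position of index $j$ in $\sigma^k(z_i)$.
Then $n+u$ lies in the tile of $z_i$, at a distance from its left endpoint that belongs to $(j,j+1)$.
It suffices to define $F_b(t)$ as the image by $f\circ\phi$ of the letter of index $\lfloor t\rfloor$ in $\sigma^k(b)$, or $0$ if there is no such letter.
\end{proof}

\subsection{Gowers norms and regular functions}

For $s\geq 2$ and a bounded real function $\varphi$ with compact support, the Gowers norm is defined by
$$
\|\varphi\|_{U^s}^{2^s}=\int_{\RR^s}\int_\RR\prod_{\omega\in\{0,1\}^s}\varphi(x+\omega\cdot h)\,dx\,dh .
$$
It is a translation invariant norm.
On functions bounded by a constant and supported in an interval of length $H$, a change of size $\eta H$ in $L^1$ changes $\|\varphi\|_{U^s}^{2^s}$ by $O(\eta H^{s+1})$.
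We put $\gamma_s=(s+1)/2^s$, so that the trivial bound is $\|\varphi\|_{U^s}\ll H^{\gamma_s}$.

\begin{lemma}
\label{lemma:vonneumann}
Let $h_1,\dots,h_s$ be independent random variables with values in $[-2H,2H]$ and densities at most $K/H$.
For each $j$, let $b_j:\RR^s\to[-1,1]$ be a measurable function that does not depend on the $j$-th variable.
Then, for any bounded measurable $\varphi$,
$$
\Big|\EE\,\varphi(h_1+\dots+h_s)\prod_jb_j(h)\Big|\ll_s K^sH^{-\gamma_s}\|\varphi\one_{[-2sH,2sH]}\|_{U^s}.
$$
\end{lemma}

\begin{proof}
Replace $\varphi$ by $\varphi\one_{[-2sH,2sH]}$ and work on the circle $\RR/16sH\ZZ$ with its Haar probability.
At the cost of a factor $O(K^s)$, the density of $h_i$ can be absorbed in some $b_j$ with $j\neq i$.
Then $s$ applications of the Cauchy--Schwarz inequality remove the $b_j$ and leave the Gowers norm of $\varphi$ on the circle.
No cube with vertices in the support wraps around the circle, so this norm is $(16sH)^{-\gamma_s}\|\varphi\|_{U^s}$.
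\end{proof}

\begin{defi}
Two $\alpha$-tilings $T,T'$ for the same substitution form a {\em uniform pair} if, for every step function $F$ and every $s\geq 2$, there is $c>0$ such that
$$
\|(F^T-F^{T'})\one_I\|_{U^s}\ll H^{\gamma_s-c}
$$
for all $H\geq 1$ and all intervals $I$ of length at most $H$.
\end{defi}

Let $\mathcal O$ be the ring of all algebraic integers.
A bounded function $W$ on $\RR$ is {\em $Q$-regular} if, for every $\eta>0$, there are trigonometric polynomials $P,P'$ with frequencies in $\RR\cap\mathcal O[1/Q]$ such that $|W-P|\leq P'$ everywhere and $P'$ has mean at most $\eta$.
Sums and products of $Q$-regular functions are $Q$-regular.

\section{Proof of Theorem \ref{theo:main}}

\subsection{Results from the literature}

The first statement gathers results of \cite{Sol97,Sol07,BK13}.
Its three numbered items can be read in this form in \cite[Theorem 1]{Bar15}.

\begin{theo}
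\label{theo:tilings}
Let $\sigma$ be primitive with Pisot dominating eigenvalue $\alpha$, and suppose that $\Omega$ contains no periodic tiling.
Then the flow on $\Omega$ is minimal, it has a unique invariant probability $\mu$, and $\Phi$ is a homeomorphism of $\Omega$.
Its eigenfunctions can be chosen continuous, and they define a factor map $g:\Omega\to\TT$ onto a translation flow on a compact abelian group.
If $\theta$ is an eigenvalue and $v$ is the distance between two tiles with the same label, then $\ee(\theta v\alpha^k)\to 1$.
Moreover there is an integer $m$ such that:
\begin{enumerate}
\item all fibres of $g$ are finite, and almost all have $m$ elements;
\item every fibre contains $m$ tilings of which no two have a tile in common;
\item up to translation, there are finitely many pairs of intersecting tiles taken from two tilings of a same fibre.
\end{enumerate}
\end{theo}

\begin{theo}
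\label{theo:hk}
\cite[Sections 3, 4, 9 and 13]{HK05}
An ergodic invertible system $(Y,\mu,S)$ has factors $Z_1\subset Z_2\subset\cdots$ with the following properties.
The factor $Z_1$ is the Kronecker factor, and, for $j\geq1$, $Z_{j+1}$ is an extension of $Z_j$ by a connected compact abelian group.
If $s\geq 2$ and $w_\omega$, $\omega\in\{0,1\}^s$, are bounded functions with $\EE(w_0\mid Z_{s-1})=0$, then the averages of
$\int\prod_\omega w_\omega\circ S^{\omega\cdot n}\,d\mu$
over boxes of $\ZZ^s$ tend to $0$ when all the sides of the boxes tend to infinity.
\end{theo}

From number theory we use Vaughan's identity and the prime number theorem in arithmetic progressions (see \cite{Dav00}).
We also use Vinogradov's theorem that $\ee(p\theta)$ has mean zero when $\theta$ is irrational, and elementary properties of the logarithmic Weil height (see \cite{BG06}).

\subsection{The regular part and the uniform part}

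\begin{prop}
\label{prop:structure}
Let $\sigma$ be primitive and let $T\in\Omega$ be an $\alpha$-tiling.
After replacing $\sigma$ and $\alpha$ by a power, there are $\alpha$-tilings $T_1=T,T_2,\dots,T_m$ and an integer $Q$ such that:
\begin{enumerate}
\item for every step function $F$, the function $F^\sharp=\frac1m\sum_jF^{T_j}$ is $Q$-regular;
\item every pair $(T,T_j)$ is uniform.
\end{enumerate}
\end{prop}

\begin{proof}
If $T$ is periodic, its period lies in $\QQ(\alpha)$ and we take $m=1$.
Otherwise we use Theorem \ref{theo:tilings}.

\medskip
\noindent{\em Step 1: the tilings $T_j$.}
Consider the $m$-tuples of tilings that lie in a same fibre and of which no two have a tile in common.
By items (2) and (3) of Theorem \ref{theo:tilings}, they form a non-empty compact set, invariant under the flow.
Let $\Omega'$ be a minimal subset of it.
Its first projection is $\Omega$, so it contains a tuple $(T_1,\dots,T_m)$ with $T_1=T$.
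The composition of an eigenfunction with $\Phi$ is an eigenfunction.
Hence $\Phi$ maps the finite fibre of $T$ injectively into itself, and a power of $\Phi$ fixes every $T_j$.

\medskip
\noindent{\em Step 2: regularity.}
Let $\theta$ be an eigenvalue, fix $v\neq0$ as in Theorem \ref{theo:tilings}, and let $P_\alpha$ be the minimal polynomial of $\alpha$.
For large $k$, the integers nearest to $\theta v\alpha^k$ satisfy the recurrence defined by $P_\alpha$.
It follows that $\theta v\in\QQ(\alpha)$ and that $\theta v\alpha^k$ has an integral trace for large $k$.
Thus $\theta v\in P_\alpha'(\alpha)^{-1}\ZZ[\alpha,\alpha^{-1}]$, and all eigenvalues lie in $\mathcal O[1/Q]$ for a suitable $Q$.

Consider the function $(U_j)\mapsto\frac1m\sum_jF(U_j)$ on $\Omega'$.
For $z\in\TT$, let $G^+(z)$ be the maximum of its upper semicontinuous envelope over the tuples above $z$, and $G^-(z)$ the minimum of its lower semicontinuous envelope.
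Then $G^+$ is upper and $G^-$ is lower semicontinuous.

Call a tiling {\em critical} if the origin is a vertex or a step of $F$.
The points $z$ whose fibre contains a critical tiling form a closed set.
As fibres are finite, this set meets each orbit for countably many times only, so it has measure zero.
Hence, for almost every $z$, the tuples above $z$ are orderings of the fibre $g^{-1}(z)$ and $F$ is continuous at each point of this fibre.
So $G^+=G^-$ almost everywhere.
Therefore there are real trigonometric polynomials on $\TT$, one below $G^-$ and one above $G^+$, with arbitrarily close integrals.
Restricting them to the orbit of $g(T)$ proves (1).

\medskip
\noindent{\em Step 3: the Gowers norms tend to zero.}
Fix $j$, $s$ and $F$ with $|F|\leq1$, and put $D=F^T-F^{T_j}$.
For a bounded real function $w$ on $\Omega$, let $w^U(x)=w(U-x)$ and
$$
N_H(w)=H^{-\gamma_s}\Big(\int_\Omega\|w^U\one_{[0,H]}\|_{U^s}^{2^s}\,d\mu(U)\Big)^{1/2^s}.
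$$
This is a seminorm, and $N_H(w)^{2^s}\leq\|w\|_\infty^{2^s-1}\|w\|_1$.

Choose $t>0$ such that the time $t$ map of the flow is ergodic.
Its Kronecker factor is then $\TT$.
As $g$ has finite fibres, the connected groups of Theorem \ref{theo:hk} are trivial, and $Z_{s-1}=\TT$.
Let $w=F-\EE(F\mid\TT)$. We have
$$
N_H(w)^{2^s}=H^{-s-1}\int_{\RR^s}\Big(H-\sum_i|h_i|\Big)_+\int_\Omega\prod_\omega w(U-\omega\cdot h)\,d\mu(U)\,dh .
$$
Write $h=tn+u$ with $n\in\ZZ^s$ and $u\in[0,t)^s$, and approximate the weight by functions that are constant on boxes.
Theorem \ref{theo:hk}, applied for each $u$, and dominated convergence give $N_H(w)\to0$.
Approximating $\EE(F\mid\TT)$ in $L^1$, we find continuous functions $G$ on $\TT$ for which $\limsup_HN_H(F-G\circ g)$ is arbitrarily small.

The map $U\mapsto\|(F-G\circ g)^U\one_{[0,H]}\|_{U^s}$ is continuous.
By unique ergodicity, we may compute $N_H(F-G\circ g)$ along the orbit of $T$ as well as along the orbit of $T_j$.
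Since $(G\circ g)^T=(G\circ g)^{T_j}$, the triangle inequality gives
\begin{equation}
\label{eq:mean}
\lim_{H\to\infty}\limsup_{X\to\infty}\frac1X\int_0^XH^{-s-1}\|D\one_{[x,x+H]}\|_{U^s}^{2^s}\,dx=0 .
\end{equation}

Now $D$ is a step function of $T\vee T_j$.
Let $b$ be a label of this tiling and define $D_{b,k}$ as in \eqref{eq:selfsim}.
By minimality of $\Omega'$ and finiteness of the set of labels, $b$ occurs with bounded gaps.
So its supertile of order $k$, whose length is $H=\alpha^k\ell_b$, occurs with gaps $O(H)$.
Let $0<\eta<1/2$.
The points $x$ within $\eta H$ of the beginning of such a supertile have lower density $\gg\eta$.
For these points the integrand in \eqref{eq:mean} is $\ell_b^{-s-1}\|D_{b,k}\|_{U^s}^{2^s}+O(\eta)$, and elsewhere it is non-negative.
As $\eta$ is arbitrary, $\|D_{b,k}\|_{U^s}\to0$ when $k\to\infty$.

\medskip
\noindent{\em Step 4: they do so exponentially fast.}
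For labels $\mathbf b=(b_\omega)$ and $\mathbf v=(v_\omega)\in\Gamma^{2^s}$, put
$$
I_k(\mathbf b,\mathbf v)=\int_{\RR^s}\int_\RR\prod_\omega D_{b_\omega,k}(x+\omega\cdot h-v_\omega)\,dx\,dh .
$$
We have $D_{b,k+1}(t)=\sum D_{b',k}(\alpha t-w)$, the sum being over the tiles $(b',w)$ of $\Phi(b,0)$. Hence
\begin{equation}
\label{eq:recursion}
I_{k+1}(\mathbf b,\mathbf v)=\alpha^{-s-1}\sum I_k(\mathbf b',\alpha\mathbf v+\mathbf w),
\end{equation}
where each $(b'_\omega,w_\omega)$ runs over $\Phi(b_\omega,0)$.
Subtracting from $\mathbf v$ an affine function of $\omega$ does not change $I_k$.
We use this to normalize $\mathbf v$, so that $v_\omega=0$ whenever $\omega$ has at most one non-zero coordinate.
This normalization is linear.

If we start from $\mathbf v=0$ and iterate \eqref{eq:recursion}, the normalized vectors keep bounded conjugates, because $\alpha$ contracts them.
If a normalized vector has a large real coordinate, the supports do not meet and $I_k=0$ for all $k$.
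So only finitely many pairs $(\mathbf b,\mathbf v)$ matter, and $\|D_{b,k}\|_{U^s}^{2^s}$ is a linear recurrent sequence.
By Step 3 it decreases exponentially.
Thus, for some $c\in(0,\gamma_s)$, the restriction of $D$ to any supertile of order $k$ has norm $O(\alpha^{k(\gamma_s-c)})$.

An interval of length at most $H$ is the disjoint union of at most two pieces of tiles and of $O(1)$ supertiles of each order $k$ with $\alpha^k\ll H$.
The triangle inequality proves (2).
\end{proof}

\subsection{Cutting into blocks}

Let $\Lambda$ be the von Mangoldt function, and let $c_Q$ be the density of the integers coprime to $Q$.
For a bounded function $W$ on $\RR$ we define
\begin{align*}
\mathcal P_X(W)&=\frac2X\int_{1/4}^{3/4}\sum_{1\leq n\leq X}\Lambda(n)W(n+u)\,du,\\
\mathcal N_X(W)&=\frac2{c_QX}\int_{1/4}^{3/4}\sum_{1\leq n\leq X,\ (n,Q)=1}W(n+u)\,du .
\end{align*}
Our goal in this subsection and the next two is the following estimate.

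\begin{prop}
\label{prop:key}
Let $(T,T')$ be a uniform pair of $\alpha$-tilings and let $F$ be a step function.
For $2\leq i\leq r$, let $G_i$ be a step function of an $\alpha_i$-tiling, where $\alpha_i$ and $\alpha$ are multiplicatively independent.
Put $W=(F^T-F^{T'})G_2\cdots G_r$.
Then there is $c>0$ such that, for every $Q$, both $\mathcal P_X(W)$ and $\mathcal N_X(W)$ are $O(X^{-c})$.
\end{prop}

We may suppose that $F$ and the $G_i$ are bounded by $1$.
We use three constants, which will be chosen in this order: an integer $B\geq4$, a number $\lambda$ with $0<\lambda<1/(B+2)$, and a number $\kappa\in(0,1/4]$.
We take $X$ large and put
$$
R=X^\lambda,\qquad H=R^{1/2},\qquad\varepsilon=R^{-\kappa}.
$$

We describe the construction for $\alpha$. The same one is made for each $\alpha_i$.
Let $L$ be the least integer with $\alpha^L\geq R$.
Choose $\Gamma$ and $C_0$ as in Lemma \ref{lemma:vertices}, common to $T$ and $T'$.
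Fix a Lipschitz function $\chi:\RR^{d-1}\to[0,1]$, equal to $1$ on the ball of radius $C_0$ and to $0$ outside the ball of radius $2C_0$ (if $d=1$, take $\chi=1$).
Choose $\rho>0$ such that every non-zero $v\in\Gamma$ with $|v^*|\leq4C_0$ satisfies $|v|>2\rho$.
For $\psi:\RR\to[-1,1]$ supported in an interval of length $2\rho$, put
$$
[\psi](x)=\sum_{v\in\Gamma}\chi(v^*)\psi(x-v).
$$
At most one term of this sum is non-zero.

Cut each interval $[0,\ell_a)$ into finitely many half-open intervals $J$ of length at most $\rho$.
We call $S=(a,J)$ a {\em state}, and we let $E_S$ be the step function equal to $\one_J$ on the label $a$ and to $0$ on the other labels.
If $x$ lies in the tile $(a,v)$ and $x-v\in J$, then $v$ gives the only possible non-zero term of $[\one_JF_{a,L}](x)$, and $\chi(v^*)=1$.
So \eqref{eq:selfsim} becomes
\begin{equation}
\label{eq:onestep}
F^T(\alpha^Lx)=\sum_{S=(a,J)}[\one_JF_{a,L}](x)\,E_S^T(x).
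\end{equation}
The same identity holds for $T'$, {\em with the same functions in brackets}.
It also holds for the step functions of $T\vee T'$, with the states of that tiling.

Let $\psi$ be a function $\one_JF_{a,L}$ as in \eqref{eq:onestep}, and let $\tilde\psi$ be its convolution with the uniform probability on $[0,\varepsilon\alpha^{-L}]$.
We call
$$
\varphi(x)=[\tilde\psi](\alpha^{-jL}x)
$$
an {\em $\alpha$-block of level $j$}.
Blocks are bounded by $1$ and have the two following properties.

\begin{enumerate}
\item[(B1)]
{\it There is a fixed vector $\xi\in\QQ(\alpha)^d$ such that $\varphi(x)=\Psi(\alpha^{-jL}x\,\xi)$, where $\Psi$ is an $O(R^2)$-Lipschitz function on $\RR^d/\ZZ^d$.}
\item[(B2)]
{\it Let $\mathcal H=\{\eta\in\Gamma\mid|\eta|\leq H,\ |\eta^*|\leq\varepsilon\}$. If $j\neq B+1$ and $\eta\in\mathcal H$, then $\varphi(x+\alpha^{BL}\eta)=\varphi(x)+O(\varepsilon)$ for all $x$.}
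\end{enumerate}

Indeed, $[\tilde\psi]$ is the restriction to $\RR\times\{0\}$ of $(x,w)\mapsto\sum_v\chi(v^*-w)\tilde\psi(x-v)$.
This function is $\Gamma$-periodic and $O(\alpha^L/\varepsilon)$-Lipschitz.
The coordinates of $(1,0)$ in a basis of $\Gamma$ are the elements of the dual basis for the trace form. This gives (B1).
If $j\leq B$, the shift in (B2) moves the argument of $[\tilde\psi]$ by an element of $\Gamma$ whose conjugates are at most $\varepsilon$, so only $\chi$ is affected.
If $j\geq B+2$, it moves the argument by at most $H\alpha^{-2L}$, and $H\alpha^{-L}/\varepsilon\leq\varepsilon$.

\begin{lemma}
\label{lemma:blocks}
There is a function $\widetilde W$ on $\RR$ with $\int_0^{2X}|W-\widetilde W|\ll\varepsilon X$, which is a sum of boundedly many products of blocks.
Each product contains one $\alpha$-block of each level $1,\dots,n$, where $B+1\leq n\ll1/\lambda$, and $O(1/\lambda)$ blocks for each $\alpha_i$.
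Moreover, its $\alpha$-block $\varphi_0$ of level $B+1$ has the following property.
\begin{enumerate}
\item[(B3)]
For every $x$, the function $\varphi(z)=\varphi_0(x+\alpha^{BL}z)$ is $O(1/\varepsilon)$-Lipschitz.
For every $s\geq2$ it satisfies $\|\varphi\one_{[-2sH,2sH]}\|_{U^s}\ll H^{\gamma_s-c_s}$, where $c_s>0$ does not depend on $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:onestep} $B$ times to $F^T$ and to $F^{T'}$.
This writes $F^T(x)-F^{T'}(x)$ as a sum of terms
$$
\prod_{j=1}^B[\psi_j](\alpha^{-jL}x)\cdot D(\alpha^{-BL}x),\qquad D=E_S^T-E_S^{T'}.
$$
Since $D$ is a step function of $T\vee T'$, we can go on with \eqref{eq:onestep} for this tiling.
We stop at the first level $n$ such that $\alpha^{nL}\geq C_1X$, where $C_1$ is so large that all the functions $E_S$ are constant on $[0,2/C_1]$.
For $0\leq x\leq2X$ the last factor is then the constant $0$ or $1$.
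We expand the $G_i$ in the same way, and we obtain $\widetilde W$ by replacing each $\psi$ by $\tilde\psi$.

A function $[\psi]$ has $O(1)$ steps in any interval of length $\alpha^{-L}$.
So the smoothing at level $j$ costs $O(\varepsilon(X+\alpha^{(j-1)L}))=O(\varepsilon X)$ in $L^1([0,2X])$.

The Lipschitz bound in (B3) comes from that of $[\tilde\psi]$.
At level $B+1$ we have $\psi=\one_JD_{b,L}$ for some label $b$ of $T\vee T'$.
As $H\leq\alpha^L$, on an interval of length $O(H)$ the function $z\mapsto[\psi](\alpha^{-L}z)$ is a sum of $O(1)$ terms.
Each term is a constant in $[0,1]$ times a translate of some $D\one_I$ with $|I|\ll H$.
Since $(T,T')$ is uniform, the norm of this sum is $O(H^{\gamma_s-c_s})$.
Finally $\varphi$ is an average of translates of this function.
\end{proof}

\subsection{Two Diophantine lemmata}

The first one is a quantitative form of Kronecker's theorem.

\begin{lemma}
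\label{lemma:kronecker}
Let $\mathbf w,\mathbf z\in\RR^\Delta$ and $0<\tau<1$. Let $\delta>0$ be small enough in terms of $\Delta$, and put $M=\lceil\delta^{-3}\rceil$.
Suppose that every $\mm\in\ZZ^\Delta$ with $|\mm|_\infty\leq M$ satisfies $\mm\cdot\mathbf z=0$ or $\|\mm\cdot\mathbf w\|\geq\tau$.
Then there is an integer $t$ with $|t|\leq(2M+1)^\Delta/\tau$ and $\|t\mathbf w-\mathbf z\|\leq\delta$.
\end{lemma}

\begin{proof}
Let $K(\mathbf x)$ be the multiple of $\prod_i\cos^{2M}(\pi x_i)$ that has mean $1$.
Its Fourier coefficients lie in $[0,1]$ and vanish for $|\mm|_\infty>M$.
If $\|\mathbf x\|>\delta$, then $K(\mathbf x)\leq(2M+1)^\Delta\exp(-M\delta^2)<1/2$.

Let $t=t_1-t_2$, where $t_1,t_2$ are independent and uniform in $\{1,\dots,V\}$, with $V=\lceil(2M+1)^\Delta/\tau\rceil$.
Then $0\leq\EE\,\ee(t\theta)\leq(2V\|\theta\|)^{-2}$.
In the Fourier expansion of $\EE\,K(t\mathbf w-\mathbf z)$, the terms with $\mm\cdot\mathbf z=0$ are non-negative and the term $\mm=0$ is $1$.
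The other terms contribute at most $(2M+1)^\Delta(2V\tau)^{-2}\leq1/2$ in modulus.
So $K(t\mathbf w-\mathbf z)\geq1/2$ for some $t$.
\end{proof}

We write $\mathrm h$ for the logarithmic height.
A non-zero element $\gamma$ of a given number field satisfies $|\log|\gamma||\ll\mathrm h(\gamma)$.
If $\alpha,\beta>1$ are multiplicatively independent, then $\mathrm h(\alpha^k\beta^{-l})\gg\max(|k|,|l|)$.
Indeed, their vectors of logarithmic absolute values are independent over $\QQ$ and lie in a lattice, so they are independent over $\RR$.

\begin{lemma}
\label{lemma:separation}
Let $A\geq1$. For every large enough $B$ there is $C$ such that the following holds for large $R$.
Let $\beta\in\{\alpha,\alpha_2,\dots,\alpha_r\}$, let $k,l\in\NN$ with $R^{B/2}\leq\alpha^k\leq R^{3B}$, and let $\gamma\neq0$ and $\gamma'$ be elements of $\QQ(\alpha,\beta)$ of height at most $A\log R$.
Then $\zeta=\alpha^{-k}\gamma+\beta^{-l}\gamma'$ satisfies one of the following:
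\begin{enumerate}
\item $\|\zeta\|\geq R^{-C}$;
\item $\zeta=0$, $\beta=\alpha$ and $\alpha^{|k-l|}<R^{B/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the implied constants do not depend on $B$.
We have
$$
R^{-3B-O(1)}\leq|\alpha^{-k}\gamma|\leq R^{-B/2+O(1)}\leq1/4 .
$$
If $\beta^l\geq R^{4B}$, the second term of $\zeta$ is less than half the first one in modulus, and (1) holds.
Otherwise, let $n$ be the integer nearest to $\zeta$.
Then $\zeta-n$ has height $O(B\log R)$, so either (1) holds or $\zeta=n$.

Suppose $\zeta=n\neq0$. Then $|\beta^{-l}\gamma'|\geq1/2$, so $l=O(\log R)$.
Hence $\alpha^{-k}=(n-\beta^{-l}\gamma')/\gamma$ has height $O(\log R)$, which is false for large $B$.

Suppose $\zeta=0$. Then $\alpha^k\beta^{-l}=-\gamma/\gamma'$ has height $O(\log R)$.
If $\beta\neq\alpha$, multiplicative independence gives $k=O(\log R)$, which is false again.
So $\beta=\alpha$ and $|k-l|=O(\log R)$, which gives (2).
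\end{proof}

\subsection{Sums along progressions}

We now choose the constants.
Let $\Delta$ be twice the largest degree of $\alpha,\alpha_2,\dots,\alpha_r$, and put
$$
\delta=R^{-3},\qquad M=\lceil R^9\rceil,\qquad Y=R^{10\Delta+1}.
$$
Take $B$ and $C$ from Lemma \ref{lemma:separation} with $A=10\Delta+11$.
Put $\tau=R^{-C}/2$ and $V=(2M+1)^\Delta/\tau$.
The exponents here do not depend on $\lambda$.
So we can choose $\lambda<1/(B+2)$ such that $V$ and $Y$ are at most $X^{1/6}$.
The number of blocks in a product is now bounded, and $\kappa$ is chosen in the next proof.

\begin{lemma}
\label{lemma:progressions}
There are sets of positive integers $\mathcal E$ and $\mathcal E(y')$, for $y'\geq1$, such that, for all $N\geq1$,
$$
\#(\mathcal E\cap[1,N])\ll N/R,\qquad\#(\mathcal E(y')\cap[1,N])\ll N/R+X^{1/6},
$$
and such that, for every real $u$ and every finite interval $I$ of integers,
\begin{align*}
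\sum_{t\in I}\widetilde W(u+ty)&\ll\varepsilon|I|+X^{1/6}&&\hbox{if $y\geq1$ is not in $\mathcal E$},\\
\sum_{t\in I}\widetilde W(u+ty)\widetilde W(u+ty')&\ll\varepsilon|I|+X^{1/6}&&\hbox{if $y\geq1$ is not in $\mathcal E(y')$}.
\end{align*}
The implied constants do not depend on $N$, $u$, $I$, $y$ or $y'$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:blocks}, both summands are sums of boundedly many functions
$$
G(t)=\varphi_0(u+ty)\prod_{j=1}^s\varphi_j(u+ty_j).
$$
Here $\varphi_0$ satisfies (B3), the $\varphi_j$ are blocks, $y_j=y$ for the blocks of the first factor $\widetilde W$, and $y_j=y'$ for those of the second one.
The number $s$ is at least $2$ and is bounded independently of $X$ and $\kappa$.
By (B1), $\varphi_j(x)$ is an $O(R^2)$-Lipschitz function of $x\,\xi_j$ modulo $1$.
The vector $\xi_j$ has the form $\beta^{-l}\xi$, where $\beta\in\{\alpha,\alpha_2,\dots,\alpha_r\}$ and $\xi$ is the fixed vector attached to $\beta$.
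For $\varphi_0$ we have $\beta=\alpha$ and $l=(B+1)L$.

Say that $j\geq1$ is {\em near} if $\varphi_j$ is an $\alpha$-block of the first factor whose level lies in $[B/2,2B]$, and {\em far} otherwise.
A near block does not have level $B+1$, so it satisfies (B2).

\medskip
\noindent{\em Step 1: the shifts.}
We claim that, if $y$ avoids an exceptional set as in the statement, then for each $j\geq1$ and each real $h$ there is an integer $t$ with $|t|\leq V$ and
\begin{equation}
\label{eq:shifts}
\|(ty-h)\xi_0\|\leq\delta,\qquad
\begin{cases}
\|(ty-h)\xi_j\|\leq\delta&\hbox{if $j$ is near},\\
\|ty_j\xi_j\|\leq\delta&\hbox{if $j$ is far}.
\end{cases}
\end{equation}
We apply Lemma \ref{lemma:kronecker} to $\mathbf w=(y\xi_0,y_j\xi_j)$.
The target is $\mathbf z=(h\xi_0,h\xi_j)$ if $j$ is near, and $\mathbf z=(h\xi_0,0)$ if $j$ is far.
Let $\mm=(\mm_0,\mm_j)$ with $|\mm|_\infty\leq M$, and put $\zeta_0=\mm_0\cdot\xi_0$ and $\zeta_j=\mm_j\cdot\xi_j$.
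Then $\mm\cdot\mathbf w=y\zeta+\nu$, where
$$
(\zeta,\nu)=
\begin{cases}
(\zeta_0+\zeta_j,\,0)&\hbox{if $\varphi_j$ belongs to the first factor},\\
(\zeta_0,\,y'\zeta_j)&\hbox{if it belongs to the second one}.
\end{cases}
$$
We need only consider those $\mm$ with $\zeta\neq0$ when $j$ is near, and those with $\zeta_0\neq0$ when $j$ is far, since $\mm\cdot\mathbf z=0$ for the others.

For such an $\mm$ and $1\leq q\leq Y$, we apply Lemma \ref{lemma:separation} to $q\zeta$.
Its coefficients $q\,\mm_0\cdot\xi$ and $q\,\mm_j\cdot\xi$ have height at most $A\log R$.
As the first term we take $q\zeta_0$, or $q\zeta_j$ if $j$ is near and $\zeta_0=0$. In both cases $R^{B/2}\leq\alpha^k\leq R^{3B}$.
Alternative (2) of that lemma cannot occur.
For near blocks and for blocks of the second factor, this is because $\zeta\neq0$.
For a far block of the first factor, either $\beta\neq\alpha$ or its level differs from $B+1$ by at least $B/2$.
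Therefore
$$
\|q\zeta\|\geq2\tau\qquad\hbox{for } 1\leq q\leq Y.
$$
It follows that the integers $y$ with $\|y\zeta+\nu\|<\tau$ are more than $Y$ apart.
At most $N/Y+1$ of them lie in $[1,N]$, and at most $N/Y$ if $\nu=0$, because $y=0$ is then one of them.
There are $O(R^{10\Delta})=O(Y/R)$ choices for $\mm$ and for the type and level of the block.
We take for $\mathcal E$, or $\mathcal E(y')$, the union of the corresponding sets of positive $y$.
This proves the claim, and $\mathcal E$ does not meet $[1,Y]$.

\medskip
\noindent{\em Step 2: removing the blocks.}
For $\eta\in\mathcal H$, let $t_j(\eta)$ be given by \eqref{eq:shifts} with $h=\alpha^{BL}\eta$.
Shifting $t$ by $t_j(\eta)$ changes $\varphi_j(u+ty_j)$ by $O(\varepsilon)$.
For a far block this follows from $R^2\delta\leq\varepsilon$, and for a near block from this inequality and (B2).
Hence, for $\eta_1,\dots,\eta_s\in\mathcal H$,
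$$
G\Big(t+\sum_jt_j(\eta_j)\Big)=\varphi(\eta_1+\dots+\eta_s)\prod_jb_j(\eta_1,\dots,\eta_s)+O(\varepsilon),
$$
where
$$
\varphi(z)=\varphi_0(u+ty+\alpha^{BL}z),\qquad
b_j=\varphi_j\Big(u+\Big(t+\sum_{i\neq j}t_i(\eta_i)\Big)y_j\Big).
$$
The function $b_j$ does not depend on $\eta_j$.

There are $\gg H$ vertices of $T$ in $[0,H]$.
Cut the ball containing their conjugates into $O(\varepsilon^{1-d})$ pieces of diameter at most $\varepsilon$, and take differences inside the most populated piece.
This shows that $\#\mathcal H\gg H\varepsilon^{d-1}$.

Take the $\eta_j$ uniform in $\mathcal H$ and the $u_j$ uniform in $[0,\varepsilon^2]$, all independent, and put $h_j=\eta_j+u_j$.
The points of $\mathcal H$ are more than $2\rho$ apart.
So $h_j$ determines $\eta_j$, and its density is $O(\varepsilon^{-d-1}/H)$.
By (B3), replacing $\varphi(\sum\eta_j)$ by $\varphi(\sum h_j)$ costs $O(\varepsilon)$.
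Lemma \ref{lemma:vonneumann} and (B3) now give, for every $t$,
$$
\EE\,G\Big(t+\sum_jt_j(\eta_j)\Big)\ll\varepsilon+\varepsilon^{-(d+1)s}H^{-c_s}.
$$
We choose $\kappa$ such that $\kappa((d+1)s+1)\leq c_s/2$ for the finitely many possible values of $s$.
The right-hand side is then $O(\varepsilon)$.
It remains to sum over $t\in I$, and to observe that a shift of size $O(V)$ changes $\sum_{t\in I}G(t)$ by $O(X^{1/6})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By Lemma \ref{lemma:blocks}, replacing $W$ by $\widetilde W$ changes $\mathcal P_X$ and $\mathcal N_X$ by $O(\varepsilon\log X)$.
Fix $u\in[1/4,3/4]$ and put $w(n)=\widetilde W(u+n)$.

For large $X$, no divisor of $Q$ belongs to $\mathcal E$.
Inclusion--exclusion and Lemma \ref{lemma:progressions} thus give the bound for $\mathcal N_X$.

Vaughan's identity with both parameters equal to $X^{1/3}$, followed by a dyadic decomposition, the divisor bound and the Cauchy--Schwarz inequality, gives
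$$
\sum_{n\leq X}\Lambda(n)w(n)\ll X^{1/3}+S_1\log X+X^{o(1)}\max_{X^{1/3}\leq N\leq2X^{2/3}}\Big(\frac XNS_2(N)\Big)^{1/2},
$$
where, $I$ running over intervals of integers,
\begin{align*}
S_1&=\sum_{y\leq X^{2/3}}\ \max_{I\subset[1,X/y]}\Big|\sum_{t\in I}w(ty)\Big|,\\
S_2(N)&=\sum_{y,y'\leq N}\ \max_{I\subset[1,2X/N]}\Big|\sum_{t\in I}w(ty)w(ty')\Big|.
\end{align*}
We use Lemma \ref{lemma:progressions} outside the exceptional sets, and the trivial bound on them.
As $1/R\leq\varepsilon$, we obtain $S_1\ll\varepsilon X\log X+X^{5/6}$ and
$$
\frac XNS_2(N)\ll\varepsilon X^2+NX^{7/6}+\frac{X^{13/6}}N\ll\varepsilon X^2+X^{11/6}.
$$
These bounds are uniform in $u$, and $\varepsilon=X^{-\kappa\lambda}$. The proposition follows.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Apply Lemma \ref{lemma:sampling} and Proposition \ref{prop:structure} to each $x^{(i)}$.
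This replaces the $\alpha_i$ by powers, which are still pairwise multiplicatively independent.
Let $Q$ be the product of the $r$ integers obtained. It does not depend on the $f_i$.

Let $W_i$ be the step function of the $i$-th tiling such that $W_i(n+u)=f_i(x^{(i)}_n)$, and let $W_i^\sharp$ be the associated $Q$-regular function.
For complex $f_i$ we treat real and imaginary parts separately.
The function $W_i^\sharp$ is a linear combination of step functions of $\alpha_i$-tilings, and $W_i-W_i^\sharp$ is a linear combination of differences attached to uniform pairs.
By Proposition \ref{prop:key}, we may replace the factors of $W_1\cdots W_r$ by the $W_i^\sharp$, one after the other, and this changes $\mathcal P_X$ and $\mathcal N_X$ by $o(1)$.

Let us show that $\mathcal P_X(W)$ and $\mathcal N_X(W)$ have a common limit when $W$ is $Q$-regular.
First let $W(x)=\ee(\theta x)$ with $\theta\in\RR\cap\mathcal O[1/Q]$.
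If $\theta$ is irrational, both averages tend to $0$, the first one by Vinogradov's theorem.
If $\theta$ is rational, its denominator divides some $Q^k$.
The primes and the integers coprime to $Q$ are both equidistributed in the invertible classes modulo $Q^k$, so the two limits exist and agree.
By linearity this extends to trigonometric polynomials with such frequencies.
For a non-negative one, the common limit is at most $2/c_Q$ times its mean, as one sees on $\mathcal N_X$.
Both functionals being positive, the assertion extends to $Q$-regular functions.

We apply this to $W_1^\sharp\cdots W_r^\sharp$ and conclude that $\frac1X\sum_{n\leq X}\Lambda(n)f(n)$ converges to the mean of $f$ over the integers coprime to $Q$.
Since $\log p\sim\log X$ for almost all primes $p\leq X$, this is the first assertion of the theorem.

Finally, suppose that $f_1(x^{(1)}_n)\ee(n\theta)$ has mean zero for all $\theta$.
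The limit is also that of $\mathcal N_X(W_1W_2^\sharp\cdots W_r^\sharp)$.
The product $W_2^\sharp\cdots W_r^\sharp$ can be approximated in mean by trigonometric polynomials, and the condition $(n,Q)=1$ is periodic.
So the limit is zero.
\end{proof}

\subsection{Proofs of the corollaries}

Given a sequence $x$ and an integer $Q$, let $\hat x$ be obtained by replacing $x_n$ by a new letter whenever $(n,Q)>1$.

\begin{lemma}
\label{lemma:hat}
If $x$ is primitive $\alpha$-substitutive, then so is $\hat x$.
\end{lemma}

\begin{proof}
Let $x=\phi(z)$ with $z=\sigma^\omega(a)$, and let $M_\sigma$ be the incidence matrix.
Let $\mathbf l(w)$ be the vector of the numbers of occurrences of the letters in $w$, reduced modulo $Q$.
The sequence $\hat x$ is a coding of $z'=(z_n,\mathbf l(z_0\cdots z_{n-1}))_n$.
The latter is a fixed point of the substitution $\sigma'$ that sends $(b,\mathbf v)$, where $\sigma(b)=b_0\cdots b_k$, to the word with letters $(b_j,M_\sigma\mathbf v+\mathbf l(b_0\cdots b_{j-1}))$.

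Every point of a finite group extension of a minimal system is uniformly recurrent, so $z'$ is uniformly recurrent.
As $\sigma'$ is growing, its restriction to the letters of $z'$ is primitive.
Its iterates have the same lengths as those of $\sigma$, so its dominating eigenvalue is $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:cobham}]
By Theorem \ref{theo:main} with $r=2$, we have $x_n=y_n$ for almost all integers $n$ coprime to $Q$.
So $\hat x$ and $\hat y$ agree on a set of density one.
Both are uniformly recurrent, hence they have the same factors.
Two primitive substitutive sequences with the same factors and with multiplicatively independent dominating eigenvalues are periodic \cite{Dur98}.
Being periodic and equal almost everywhere, $\hat x$ and $\hat y$ are equal. We take $z=\hat x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:dichotomy}]
A letter that occurs in $x$ at a prime not dividing $Q$ occurs in $\hat x$.
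It then occurs in $\hat x$ with bounded gaps, and Theorem \ref{theo:main} gives it a positive frequency along the primes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:gelfond}]
The sequence $s_q(n)\bmod m$ is a fixed point of the primitive substitution $a\mapsto a(a+1)\cdots(a+q-1)$ on $\ZZ/m\ZZ$, so it is Pisot $q$-substitutive.
Suppose that $m$ is coprime to $q-1$ and does not divide $j$.
We recall why $\ee(js_q(n)/m+n\theta)$ has mean zero \cite{Gel68}.
Its sum over $n<q^k$ is $\prod_{i<k}\sum_{a<q}\ee(a\theta_i)$, where $\theta_i=j/m+q^i\theta$.
Since $q\theta_i-\theta_{i+1}=(q-1)j/m$ is not an integer, two consecutive $\theta_i$ cannot both be close to integers.
So this sum is $o(q^k)$, and any initial interval splits into such blocks and a bounded remainder.
By the last assertion of Theorem \ref{theo:main}, every non-trivial character of $\prod_i\ZZ/m_i\ZZ$ has mean zero along the primes.
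\end{proof}

\end{document}
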